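# Bäcklund Transformations and Loop Group Actions on Sobolev Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Terng and Uhlenbeck proved that the rational loops satisfying the $U(n)$-reality condition act on the rapidly decaying solutions of the $u(n)$-hierarchy. We enlarge the rational loops to a group of quotients of bounded holomorphic functions on the upper half plane. For $-\frac12<s\le 0$, this group acts globally and transitively on all solutions of class $H^s$, with no assumption on the spectrum. We also determine exactly which loops holomorphic at infinity preserve finite mass. As a consequence, every local flow of the $u(n)$-hierarchy is globally well-posed in $H^s(\mathbb R)$ for every $s>-\frac12$. For $n=2$ this confirms a suggestion of Koch and Tataru about the focusing NLS hierarchy.

**Table of Contents**

1. Introduction
2. A factorization theorem
3. Potentials in Sobolev spaces
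4. The action on potentials
5. The action on solutions
6. Well-posedness of the $u(n)$-hierarchy
7. Loops that preserve finite mass

## 1. Introduction

A classical Bäcklund transformation adds one soliton to a known solution. Terng and Uhlenbeck [TU2] showed that, for the ZS-AKNS flows with a unitary reality condition, these transformations generate a group of rational loops. A rational loop changes only finitely many eigenvalues, so the orbits of this group are small. We construct a larger group that has a single orbit, even on solutions that are only distributions.

Fix a non-scalar diagonal $a\in u(n)$, an element $b\in u(n)$ that is a polynomial in $a$, and an integer $j\ge1$. A *potential* takes values in the orthogonal complement of the centralizer of $a$ in $u(n)$. The $j$-th flow is the compatibility condition for
$$E_x=E(a\lambda+u),\qquad E_t=EB,\qquad B=\sum_{i=0}^jQ_{b,i}(u)\lambda^{j-i}.$$
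Here $Q_{b,0}=b$, and the other $Q_{b,i}$ are differential polynomials without constant term ([TU2], Section 2). The solution with $E(0,0)=I$ is the *trivialization* of $u$. These flows include the focusing NLS and modified KdV equations, their matrix versions, and the $n$-wave equation.

Let $G_+$ be the group of entire $GL(n,\mathbb C)$-valued maps with $g(\bar\lambda)^*g(\lambda)=I$. Let $G_-$ be the group of germs holomorphic at $\infty$ that satisfy the same condition and $g(\infty)=I$. Let $G^m_-\subset G_-$ consist of the rational maps. The main theorem of [TU2] (Theorem 5.9) says that the factorization $gE=\tilde E\tilde g$ defines an action of $G_-^m$ on the Schwartz solutions of each flow.

For $-\frac12<s\le0$ we define a group $\mathcal G_s\supset G_-^m$ and prove:

1. The factorization $gE=\tilde E\tilde g$ exists and is unique for all $g\in\mathcal G_s$ and $E\in G_+$ (Theorem 2.7).
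2. It defines a **transitive** action of $\mathcal G_s$ on $H^s$, and on the $H^s$ solutions of each flow. This extends the action of [TU2] (Theorems 4.3 and 5.2).
3. Each flow extends from smooth data to a continuous global flow on $H^s$, for **every** $s>-\frac12$ (Theorem 6.3).
4. An element of $G_-$ preserves finite mass if and only if it is a scalar multiple of an element of $\mathcal G_0$ (Theorem 7.1).

The range in (3) is optimal, since NLS has norm inflation for $s\le-\frac12$ ([Ki]; see also [HKV]).

The closest precedent for (2) is [TU1]. There, loops that are smooth up to the real axis describe Schwartz potentials through the generic scattering data of Beals and Coifman [BC]. Zhou [Z2] treated spectral singularities in weighted spaces. Koch and Tataru [KT2] added finitely many solitons to $H^s$ data when $n=2$. Hardy space descriptions of square summable discrete potentials appear in [Ts] and [ABOT]. Kotani, Wang, Xu and Zhang [KWXZ] construct the scalar NLS hierarchy by Toeplitz operators for data with several bounded derivatives.

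Statement (3) was proved for scalar NLS and mKdV, with either sign, by Harrop-Griffiths, Killip and Vişan [HKV]. For the higher scalar flows, the $H^s$ results of Grünrock [Gr] and Adams [Ad] require a positive regularity that grows with the order. Koch and Tataru ([KT2], Section 1.1) raised the possibility that the whole hierarchy is well-posed for all $s>-\frac12$.

The method rests on one observation. Since $E$ and $\tilde E$ are unitary on the real line, $g$ and $\tilde g$ have the same determinant and the same boundary norm. These two invariants control $\tilde g$, however fast $E$ grows. Compactness and uniqueness of the factorization then make all the flows weakly continuous, without any dispersive estimate. To pass to norm continuity we use the logarithm of the transmission coefficient as a conserved quantity, following [KT1] and [KVZ].

Sections 2 and 3 contain the estimates for loops and for potentials. Sections 4 and 5 construct the actions, and Sections 6 and 7 prove (3) and (4). We do not treat the $-1$-flow, the nonlocal flows, or non-compact real forms. Nor do we identify the subgroup of $\mathcal G_0$ that preserves $H^s$ for $s>0$.

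## 2. A factorization theorem

In Sections 2–5 we fix $-\frac12<s\le0$. Matrices carry the Hilbert–Schmidt norm $|\cdot|$. Bounded holomorphic functions on the upper half plane $\mathbb C_+$ are identified with their boundary values. The symbol $\asymp$ means comparable up to constants.

**2.1 Definition.** Let $S_s$ be the set of bounded holomorphic maps $g:\mathbb C_+\to gl(n,\mathbb C)$ with
$$\int_{\mathbb R}(1+\xi^2)^s|g(\xi)-I|^2\,d\xi<\infty .$$
Let $\mathcal G_s$ be the set of quotients $g/p$, where $g\in S_s$ and $p$ is a scalar function with $pI\in S_s$. A subset of $S_s$ is *bounded* if $\sup|g|$ and this integral are bounded on it. We write $g_\nu\to g$ for a bounded sequence that converges locally uniformly.

By Montel's theorem and weak lower semicontinuity, bounded sequences have convergent subsequences in $S_s$.

For $\kappa,\rho\ge1$ put
$$P_\kappa\phi=\frac1\pi\int\frac{\kappa\,\phi(\xi)}{\xi^2+\kappa^2}\,d\xi,\qquad [f]_\rho=\begin{cases}\int_\rho^\infty\kappa^{2s}f(\kappa)\,d\kappa,&s<0,\\ \sup_{\kappa\ge\rho}\kappa f(\kappa),&s=0.\end{cases}$$
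For $\sigma<s$ and $\phi\ge0$ we have, uniformly in $\rho$,
$$\Big[\kappa^{-1-2\sigma}\int(\kappa^2+\xi^2)^\sigma\phi\,d\xi\Big]_\rho\asymp\int(\rho^2+\xi^2)^s\phi\,d\xi. \tag{2.1}$$
This follows from Fubini's theorem if $s<0$, and from monotone convergence if $s=0$. Also, for $g=I+X\in S_s$,
$$|X(i\kappa)|^2\le P_\kappa|X|^2\le\kappa^{-1-2s}\int(1+\xi^2)^s|X|^2d\xi. \tag{2.2}$$
Thus $g(i\kappa)\to I$. The set $S_s$ is closed under products, and it contains $(\det g)I$ and the adjugate of $g$. Hence $\mathcal G_s$ is a group.

**2.2 Examples.** An element of $G_-^m$ has no real poles. A finite Blaschke product removes its poles in $\mathbb C_+$, so $G^m_-\subset\mathcal G_0\subset\mathcal G_s$.

Let $z_l\in\mathbb C_+$, and let $\pi_l$ be Hermitian projections. A finite product $g=\prod\big(I-\frac{z_l-\bar z_l}{\lambda-\bar z_l}\pi_l\big)$ satisfies $\int|g-I|^2=4\pi\sum\operatorname{Im}z_l\operatorname{rank}\pi_l$. So infinite products of Bäcklund transformations belong to $S_0$ whenever $\sum\operatorname{Im}z_l<\infty$.

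The basic invariant of a loop is
$$\Gamma_g(\kappa)=\log\frac{P_\kappa|g|^2}{n\,|\det g(i\kappa)|^{2/n}}.$$
It is non-negative, because $P_\kappa|g|^2\ge|g(i\kappa)|^2\ge n|\det g(i\kappa)|^{2/n}$.

**2.3 Lemma.** *A uniformly bounded family of holomorphic maps with $g(i\kappa)\to I$ is a bounded subset of $S_s$ if and only if $[\Gamma_g]_\rho$ is bounded on it for some $\rho$.*

PROOF. Write $g=I+X$, and suppose the family is bounded in $S_s$. By (2.2), $P_\kappa|X|^2$ is uniformly small for large $\kappa$. We have
$$P_\kappa|g|^2=n+2\operatorname{Re}\operatorname{tr}X(i\kappa)+P_\kappa|X|^2,\qquad \log|\det g|=\operatorname{Re}\operatorname{tr}X+O(|X|^2).$$
The linear terms cancel in $\Gamma_g$, so $\Gamma_g\le CP_\kappa|X|^2$. Now apply (2.1) with $\sigma=-1$.

Conversely, the variance $V(\kappa)=P_\kappa|g|^2-|g(i\kappa)|^2$ satisfies
$$V\le(1-e^{-\Gamma_g})P_\kappa|g|^2\le C\Gamma_g.$$
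Transplanting to the disc and taking the first Taylor coefficient gives $2\kappa|g'(i\kappa)|\le V(\kappa)^{1/2}$. Therefore
$$|X(i\kappa)|\le\frac12\int_1^\infty V(r\kappa)^{1/2}\,\frac{dr}r.$$
Since $[V(r\,\cdot)]_\rho\le r^{-1-2s}[V]_\rho$, Minkowski's inequality gives $[|X(i\,\cdot)|^2]_\rho\le(1+2s)^{-2}[V]_\rho$. Finally $P_\kappa|X|^2=V+|X(i\kappa)|^2$, and (2.1) applies again. ∎

Let $S^c$ be the set of $g\in S_0$ that agree near $\infty$ with an element of $G_-$.

**2.4 Lemma.** *Every $g\in S_s$ is a limit of elements of $S^c$. If $g$ varies in a bounded set, these can be taken in one bounded set. If $g-I=O(1/|\lambda|)$, the approximants $g_R$ can be chosen so that*

- *$|g_R^*g_R-I|\le|g^*g-I|$ on $\mathbb R$;*
- *$g_R^{-1}$ is bounded on $\mathbb C_+\cap\{|\lambda|\ge R_0\}$, with $R_0$ and the bound independent of $R$.*

PROOF. Replacing $g-I$ by $(g-I)/(1-i\epsilon\lambda)$ reduces the lemma to the case $g-I=O(1/|\lambda|)$. Let $w=g^*g$ for $|\xi|>R$, and $w=I$ elsewhere. As $R\to\infty$, $w-I\to0$ in $L^2$ and in $L^\infty$.

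We use the spectral factorization of $w$ ([WM]), in the following simple form. Let $\Pi$ be the orthogonal projection of $L^2$ onto the Hardy space $\mathcal H^2$. For large $R$, the equation
$$Y=-\Pi\big((w-I)(I+Y)\big)$$
is solved by contraction, and $\|Y\|_2\le2\|w-I\|_2$. Put $\theta=I+Y$. Then $w\theta=I+Z^*$ with $Z\in\mathcal H^2$. So $\theta^*w\theta-I=Z+Y+ZY$ is Hermitian and lies in $\mathcal H^2+\mathcal H^1$. It therefore vanishes.

It follows that $\theta^{-1}=I+Z$ and that $\theta^{\pm1}$ are bounded uniformly in $R$. Set $g_R=g\theta$. Then $g_R\to g$, and the two listed properties hold because $\theta$ is unitary on $(-R,R)$. Finally, $g_R$ is unitary for $|\xi|>R$, so it extends by reflection to an element of $G_-$. ∎

**2.5 Lemma.** *Let $D\in G_+$ and $M\ge1$, and let $p$ be holomorphic on $\mathbb C_+$ with $|p|\le1$. Suppose $|pD^{\pm1}|\le M$ on $\mathbb C_+\cap\{|\lambda|\le2R\}$. Then $|D|\le(M/|p(3iR)|)^C$ for $|\lambda|\le R$, where $C$ is an absolute constant.*

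PROOF. Apply the Poisson inequality for $\log|p|$ at $3iR$ in each half plane $\operatorname{Im}\lambda>\eta$, and integrate over $0<\eta<2R$. This bounds the mean of $\log(1/|p|)$ over the half disc by $C\log(1/|p(3iR)|)$. Since $|D(\bar\lambda)|=|D(\lambda)^{-1}|$, the mean of $\log^+|D|$ over $|\lambda|\le2R$ is at most $C\log(M/|p(3iR)|)$. The lemma follows because $\log^+|D|$ is subharmonic. ∎

The next result is known ([Z1], [Br]). We include the short proof.

**2.6 Proposition.** *If $g\in G_-$ and $E\in G_+$, then $gE=\tilde E\tilde g$ for unique $\tilde E\in G_+$ and $\tilde g\in G_-$. Moreover, $\det\tilde g=\det g$.*

PROOF. Birkhoff's theorem gives $gE=E_1\operatorname{diag}(\lambda^{l_i})g_1$, with $E_1$ entire and invertible, and $g_1$ holomorphic and invertible at $\infty$. The winding number of the determinant shows that $\sum l_i=0$.

Suppose $l_i>0$. Then $f=E_1e_i$ equals $gEf_-$, where $f_-$ vanishes at $\infty$. The entire function $f(\bar\lambda)^*f(\lambda)=f_-(\bar\lambda)^*f_-(\lambda)$ is then zero. So $f=0$ on $\mathbb R$, which is impossible.

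Thus all $l_i=0$, and we normalize $g_1(\infty)=I$. Liouville's theorem gives uniqueness, and with it the reality conditions and the determinant identity. ∎

For $g\in G_-$, factor $ge^{a\lambda x+b\lambda^jt}=Em$, where $m=I+m_1\lambda^{-1}+\cdots$. The factors are smooth in $(x,t)$, and $u=[m_1,a]$ solves the $j$-th flow with trivialization $E$. Moreover,
$$m_x=ma\lambda-(a\lambda+u)m,\qquad m_t=mb\lambda^j-Bm, \tag{2.3}$$
where $B$ is the polynomial part of $mb\lambda^jm^{-1}$. This is Proposition 2.13 of [TU2], whose proof applies wherever the factorization exists. Their $m$ is the inverse of ours.

**2.7 Theorem.** *Let $g\in\mathcal G_s$ and $E\in G_+$. There are unique $\tilde E\in G_+$ and $\tilde g\in\mathcal G_s$ such that $gE=\tilde E\tilde g$ on $\mathbb C_+$. For $g\in S_s$:*

(i) *$\tilde g\in S_s$, $\det\tilde g=\det g$, and $\Gamma_{\tilde g}=\Gamma_g$.*

(ii) *If $g$ varies in a bounded set and $E$ is arbitrary, then $\tilde g$ stays in a bounded set.*

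(iii) *If $g_\nu\to g$, and $E_\nu\to E$ locally uniformly, then $\tilde g_\nu\to\tilde g$, and $\tilde E_\nu\to\tilde E$ locally uniformly.*

PROOF. If $D\in G_+\cap\mathcal G_s$, then $D$ and $D^{-1}$ have a common denominator $p$ with $p(i\kappa)\to1$. Letting $R\to\infty$ in Lemma 2.5 shows that $D$ is bounded, so $D=I$. This proves uniqueness.

For existence we may assume $g\in S_s$. If $g\in S^c$, Proposition 2.6 applies, and the formula $\tilde g=\tilde E^{-1}gE$ shows that $\tilde g\in S^c$. Since $|\tilde g|=|g|$ on $\mathbb R$, the two loops have the same supremum and the same $\Gamma$.

In general, take $g_\nu\to g$ with $g_\nu\in S^c$. By Lemma 2.3, the sequence $\tilde g_\nu$ is bounded in $S_s$. The functions
$$(\det g_\nu)\tilde E_\nu=g_\nu E\operatorname{adj}\tilde g_\nu,\qquad(\det g_\nu)\tilde E_\nu^{-1}=\tilde g_\nu E^{-1}\operatorname{adj}g_\nu$$
are uniformly bounded on half discs. By Lemma 2.5 and (2.2), the $\tilde E_\nu$ form a normal family on $\mathbb C$. A subsequential limit gives the factorization and the determinant identity.

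Again $|\tilde g|=|g|$ on $\mathbb R$. This gives (i), and (ii) follows from Lemma 2.3. The same compactness argument, together with uniqueness, proves (iii). ∎

## 3. Potentials in Sobolev spaces

Write $a=iA$. After permuting the basis, $A$ has eigenvalues $\alpha_1>\dots>\alpha_k$ on consecutive blocks. Let $Y^d$ and $Y^o$ be the block diagonal and off-diagonal parts of a matrix $Y$. When applied to potentials, $H^s$ means that the entries lie in $H^s(\mathbb R)$.

Fix $-\frac12<\sigma<s$, and put $\|f\|_{\tau,\kappa}^2=\int(\kappa^2+\xi^2)^\tau|\hat f|^2$. For $-\frac12<\tau\le0$, the standard Sobolev product and embedding theorems give, after scaling,
$$\|fw\|_{\tau,\kappa}\le C\kappa^{-\frac12-\tau}\|f\|_{\tau,\kappa}\|w\|_{1+\tau,\kappa},\qquad\|w\|_\infty\le C\kappa^{-\frac12-\tau}\|w\|_{1+\tau,\kappa}. \tag{3.1}$$
Multiplication by $1_{x>0}$ is also bounded on $H^\tau$ ([St]).

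Let $E_u$ denote the solution of $E_x=E(a\lambda+u)$ with $E(0)=I$.

**3.1 Lemma.** *The map $u\mapsto E_u$ extends injectively to $H^s$, with $E_u(x)\in G_+$. If $u_\nu\rightharpoonup u$ in $H^s$, then $E_{u_\nu}\to E_u$ locally uniformly in $(x,\lambda)$.*

PROOF. For $Z=1_{x>0}e^{-\kappa x}(E-I)$, the equation reads
$$Z=(\partial+\kappa)^{-1}\big((Z+1_{x>0}e^{-\kappa x})(a\lambda+u)\big).$$
By (3.1), this is a contraction in $\|\cdot\|_{1+\sigma,\kappa}$ when $\kappa$ is large in terms of $|\lambda|$ and $\|u\|_{\sigma,1}$. The iterates vanish for $x<0$. On $[0,L]$ they depend only on the restriction of $u$ to $(-1,L+1)$. The negative half line is treated in the same way.

So $E_u$ is holomorphic in $\lambda$ and depends continuously, in $H^{1+\sigma}_{\rm loc}$, on $u\in H^\sigma_{\rm loc}$. Weak convergence in $H^s$ implies convergence in $H^\sigma_{\rm loc}$. The reality condition and the identity $u=E_u^{-1}(E_u)_x|_{\lambda=0}$ follow by density. ∎

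For $1\le r<k$, let $d_r$ be the total size of the first $r$ blocks, and let $\delta_r=\alpha_r-\alpha_{r+1}$. For an invertible matrix $m$, let $\omega_r^-(m)$ be the wedge product of its first $d_r$ columns, and $\omega_r^+(m)$ that of the remaining columns. Let $\pi_r^\pm(m)$ be the orthogonal projections onto the corresponding spans. Define
$$\ell(m)=\sum_r\delta_r\log\frac{|\omega_r^+|}{|\omega_r^-|},$$
$$F(m)=\sum_r\delta_r\Big(\operatorname{tr}A\big(\pi_r^-(I)-\pi_r^-(m)\big)+\operatorname{tr}A\big(\pi_r^+(m)-\pi_r^+(I)\big)\Big).$$
Each trace is non-negative, because the $\alpha_r$ decrease. Also $F(mh)=F(m)$ for block diagonal $h$. Writing each span as a graph over the coordinate subspace gives
$$F(I+Y)=|[A,Y]|^2+O(|Y|^3). \tag{3.2}$$

**3.2 Lemma.** *Let $u$ be locally integrable, let $g\in S_s$, and suppose $ge^{a\lambda x}=E_u(x)m(x)$ with $m(x)\in S_s$. At a point $\lambda=i\kappa$ where $\det g\ne0$,*
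$$\ell(m)_x=\kappa F(m),\qquad\kappa\int F(m)\,dx\le C\,\Gamma_g(\kappa).$$

PROOF. We have $m_x=\kappa[A,m]-um$, and $u$ is skew-Hermitian. Hence
$$\partial_x\log|\omega_r^\pm|=\kappa\operatorname{tr}A\big(\pi^\pm_r(m)-\pi_r^\pm(I)\big),$$
which is the first formula.

On the real axis, $|\omega_r^\pm(m(x))|=|\omega_r^\pm(g)|$. So at $i\kappa$,
$$\log|\omega_r^\pm(m)|\le P_\kappa\log|\omega_r^\pm(g)|,\qquad|\omega_r^+(m)||\omega_r^-(m)|\ge|\det g(i\kappa)|.$$
As $x$ varies, each $\log|\omega_r^\pm(m)|$ therefore stays in an interval of length
$$P_\kappa\log\big(|\omega_r^+(g)||\omega_r^-(g)|\big)-\log|\det g(i\kappa)|.$$
Since $|\omega_r^+||\omega_r^-|\le(|g|^2/n)^{n/2}$, Jensen's inequality bounds this length by $\frac n2\Gamma_g(\kappa)$. ∎

Substitute $m=(I+y)h$, with $y^d=0$ and $h$ block diagonal, into $m_x=\kappa[A,m]-um$. This gives
$$y_x-\kappa[A,y]=-u-(uy)^o+y(uy)^d,\qquad h_x=-(uy)^dh. \tag{3.3}$$
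Put $\epsilon_\rho(u)=\rho^{-\frac12-s}\|u\|_{s,\rho}$. It decreases continuously to $0$ as $\rho\to\infty$, uniformly on bounded subsets of $H^s$.

**3.3 Lemma.** *There is $\epsilon_0>0$ with the following property. If $\epsilon_\rho(u)\le\epsilon_0$ and $\kappa\ge\rho\ge1$, the first equation of (3.3) has a unique solution $y$ for which $\kappa^{-\frac12-\sigma}\|y\|_{1+\sigma,\kappa}$ is small. Set*
$$\mathcal E_u(\kappa)=\kappa\int F(I+y)\,dx.$$
*Then:*

(i) *$\|y\|_{1+s,\kappa}\le C\|u\|_{s,\kappa}$ and $F(I+y)\asymp|y|^2$. The function $\mathcal E_u$ is continuous in $\kappa$.*

(ii) *For two such potentials, $\|y-\tilde y\|_{1+\sigma,\kappa}\asymp\|u-\tilde u\|_{\sigma,\kappa}$. If such potentials satisfy $u_\nu\rightharpoonup u$ in $H^s$, then $y_\nu\to y$ locally uniformly.*

(iii) *$[\mathcal E_u]_\rho\asymp\|u\|_{s,\rho}^2$.*

(iv) *If $u\in L^2$, then $\kappa\mathcal E_u(\kappa)\to\|u\|_2^2$ as $\kappa\to\infty$. Every bounded solution $m$ of $m_x=\kappa[A,m]-um$ equals $(I+y)h$, with $h$ as in (3.3). If $m$ is invertible, then $\mathcal E_u(\kappa)=\ell(m)\big|_{-\infty}^{\infty}$.*

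PROOF. On off-diagonal matrices, $\mathcal R=(\partial-\kappa\operatorname{ad}A)^{-1}$ satisfies $\|\mathcal Rf\|_{1+\tau,\kappa}\asymp\|f\|_{\tau,\kappa}$. Also $\kappa^{-\frac12-\sigma}\|u\|_{\sigma,\kappa}\le\epsilon_\kappa(u)\le\epsilon_0$. By (3.1), the equation
$$y=-\mathcal R\big(u+(uy)^o-y(uy)^d\big)$$
is a contraction on a small ball, both for $\tau=\sigma$ and for $\tau=s$. With (3.2) this gives (i).

Subtracting two such equations and absorbing the small terms gives the first part of (ii). For the second part, $u_\nu\to u$ in $H^\sigma_{\rm loc}$, and $y_\nu$ is precompact in $H^{1+\sigma}_{\rm loc}$. Every limit point is the small solution for $u$.

Next, $\|\mathcal Ru\|_2\asymp\|u\|_{-1,\kappa}$, and (3.1) gives
$$\|y+\mathcal Ru\|_2\le C\epsilon_\kappa(u)\,\kappa^{-1-\sigma}\|u\|_{\sigma,\kappa}.$$
By (2.1), used with the exponents $-1$ and $\sigma$,
$$[\kappa\|\mathcal Ru\|_2^2]_\rho\asymp\|u\|_{s,\rho}^2,\qquad[\kappa\|y+\mathcal Ru\|_2^2]_\rho\le C\epsilon_0^2\|u\|_{s,\rho}^2.$$
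This proves (iii) if $\epsilon_0$ is small.

If $u\in L^2$, the same estimate shows that $\kappa[A,y]\to u$ in $L^2$. So (3.2) gives the limit in (iv). Moreover $uy\in L^1$, so the solution $h$ with $h(0)=I$ has invertible limits at $\pm\infty$. If $m$ is bounded, then $c=h^{-1}(I+y)^{-1}m$ is a bounded solution of $c_x=\kappa[A,c]$. Hence $c$ is constant and block diagonal. The last assertion follows from $\ell(m)_x=\kappa F(m)=\kappa F(I+y)$. ∎

## 4. The action on potentials

**4.1 Proposition.** *Let $g\in S_s$, and factor $ge^{a\lambda x}=E(x)m(x)$. Then $E=E_u$ for a unique $u\in H^s$, which we denote by $g*0$. The map $g\mapsto g*0$ takes bounded sets to bounded sets, and convergent sequences to weakly convergent sequences.*

PROOF. First let $g\in S^c$, so that $u=[m_1,a]$ is smooth. By (3.2), $\kappa^2F(m(x,i\kappa))\to|u(x)|^2$. Since $g\in S_0$, the function $\kappa\Gamma_g(\kappa)$ is bounded for large $\kappa$. Lemma 3.2 and Fatou's lemma give $u\in L^2$.

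Now let $g\in S^c$ vary in a bounded subset of $S_s$. Choose $\rho_0$ so that $[\Gamma_g]_{\rho_0}\le C$. If $\epsilon_{\rho_0}(u)\le\epsilon_0$, then $u$ is already bounded in $H^s$. Otherwise choose $\rho>\rho_0$ with $\epsilon_\rho(u)=\epsilon_0$. Lemmas 3.2 and 3.3 give
$$\epsilon_0^2\rho^{1+2s}=\|u\|_{s,\rho}^2\le C[\mathcal E_u]_\rho\le C[\Gamma_g]_{\rho_0}\le C.$$
This bounds $\rho$, and hence $\|u\|_{s,1}$.

For general $g$, approximate by Lemma 2.4 and take a weak limit $u$ of the potentials. Theorem 2.7(iii) and Lemma 3.1 show that $E=E_u$. The same two results give the asserted continuity. ∎

**4.2 Proposition.** *For each potential $u\in C_c^\infty$ there is $g\in S_0$ with $g*0=u$ such that:*

(i) *$|g|^2\le n$, and $\Gamma_g(\kappa)\le C\mathcal E_u(\kappa)$ in the range of Lemma 3.3.*

(ii) *$g-I=O(1/|\lambda|)$, and $g^*g-I$ decays faster than any power on $\mathbb R$.*

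PROOF. We normalize the wave function of Beals and Coifman [BC]. Let $\lambda\in\overline{\mathbb C_+}$ be large. In the first equation of (2.3), substitute $m=(I-\lambda^{-1}(\operatorname{ad}a)^{-1}u)\tilde m$. This replaces $u$ by a matrix $\tilde u=O(1/|\lambda|)$ supported in the support of $u$. Solve
$$\tilde m(x)=I-\int_{-\infty}^xe^{-\lambda(x-z)\operatorname{ad}a}(\tilde u\tilde m)^{\rm low}dz+\int_x^\infty e^{-\lambda(x-z)\operatorname{ad}a}(\tilde u\tilde m)^{\rm up}dz$$
by contraction. Here "up" is the strictly upper block triangular part, and "low" is the rest. We obtain $m=I+O(1/|\lambda|)$, uniformly in $x$. It is block upper unipotent to the left of the support and block lower triangular to the right.

To the left and right of the support, write $E_u(x)=E_\mp e^{a\lambda x}$ respectively, and put $T=E_+^{-1}E_-$. These loops lie in $G_+$ and have determinant $1$. Let $T_r$ be the leading $d_r\times d_r$ corner of $T$, and let $\Delta_r=\det T_r$.

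Since $m(x)=E_u(x)^{-1}m(0)e^{a\lambda x}$, we have $m(0)=E_-U$, where $U$ is block upper unipotent and $TU$ is block lower triangular. Thus $\Delta_r$ is a leading minor of $m(x)$ for large $x$, and $\Delta_r=1+O(1/|\lambda|)$. In block column $r+1$, the part of $U$ above the diagonal is $-T_r^{-1}T_r'$, where $T_r'$ is the corresponding part of $T$.

Set $p=\prod_r\Delta_r$ and $g=pE_-U$. For each $x$, the map $pm(x)$ is entire and equals $I+O(1/|\lambda|)$ on $\overline{\mathbb C_+}$. So it lies in $S_0$, and $g*0=u$.

On $\mathbb R$ the matrix $T$ is unitary, so the singular values $\tau_i$ of $T_r$ are at most $1$. Then
$$|T_r^{-1}T_r'|^2\le\sum_i(\tau_i^{-2}-1)\le|\Delta_r|^{-2}-1.$$
Hence $|g|^2\le|p|^2(n-1+|p|^{-2})\le n$ on $\mathbb R$, and therefore $|g|^2\le n$ on $\mathbb C_+$. The maximum principle also gives $|\Delta_r|\le1$ on $\mathbb C_+$.

Since $\det g=p^n$, we get $\Gamma_g(\kappa)\le-2\log|p(i\kappa)|$. On the other hand, Lemma 3.3(iv) gives
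$$\mathcal E_u(\kappa)=-2\sum_r\delta_r\log|\Delta_r(i\kappa)|. \tag{4.1}$$
This holds away from the zeros of $p$, and then everywhere by continuity. It proves (i).

Repeat the first substitution, using each time the off-diagonal part of the new potential. Each step leaves $T$ unchanged and makes that part smaller by a factor $O(1/|\lambda|)$. So $T^o$ decays faster than any power on $\mathbb R$. The same is then true of $U-I$, of $|p|^2-1$, and of $g^*g-I=|p|^2U^*U-I$. ∎

Scalar factors do not affect the $G_+$ factor, so $g*0$ is defined for all $g\in\mathcal G_s$.

**4.3 Theorem.** *For $f\in\mathcal G_s$ and $u\in H^s$ there is a unique $f*u\in H^s$ such that*
$$fE_u(x)\in E_{f*u}(x)\,\mathcal G_s\quad\text{for all }x.$$
*This defines a transitive action of $\mathcal G_s$ on $H^s$. The stabilizer of $0$ is the group of block diagonal loops. Every bounded subset of $H^s$ is contained in the image of a bounded subset of $S_s$ under $g\mapsto g*0$.*

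PROOF. Let $u$ lie in a bounded subset of $H^s$, and approximate it by potentials $u_\nu\in C^\infty_c$. By Lemmas 2.3 and 3.3(iii), the loops $g_\nu$ of Proposition 4.2 lie in a fixed bounded subset of $S_s$. By Proposition 4.1, any subsequential limit $g$ satisfies $g*0=u$.

Write $ge^{a\lambda x}=E_um$ and $fE_u=\tilde E\tilde f$. Then $fge^{a\lambda x}=\tilde E\,\tilde fm$, so $\tilde E=E_{(fg)*0}$. Thus $f*(g*0)=(fg)*0$. This proves the existence of the action and its transitivity.

Block diagonal loops fix $0$. Conversely, if $g\in S_s$ fixes $0$, then $e^{-a\lambda x}ge^{a\lambda x}$ is bounded in $x$ by Theorem 2.7(ii). For $\lambda\in\mathbb C_+$ this forces $g^o=0$. ∎

## 5. The action on solutions

**5.1 Definition.** Given $u\in H^s$, choose $g\in S_s$ with $g*0=u$, and factor
$$ge^{a\lambda x+b\lambda^jt}=E(x,t)\,m(x,t). \tag{5.1}$$
Put $\Phi_tu=m(0,t)*0$. We call $t\mapsto\Phi_tu$ the *$H^s$ solution* with initial value $u$, and $E$ its *trivialization*.

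Two choices of $g$ differ on the right by a block diagonal loop, which commutes with $a$ and $b$. So $E$ and $\Phi_tu$ depend only on $u$. Uniqueness in Theorem 2.7 shows that the definitions for different $s$ agree, that $\Phi_t\Phi_{t'}=\Phi_{t+t'}$, and that
$$E(x,t)=E(0,t)E_{\Phi_tu}(x).$$
Proposition 5.5 and Theorem 6.3 will justify the terminology.

**5.2 Theorem.** (i) *If $E$ is the trivialization of an $H^s$ solution and $f\in\mathcal G_s$, then the $G_+$ factor of $fE(x,t)$ is the trivialization of another $H^s$ solution. This defines a transitive action of $\mathcal G_s$ on the $H^s$ solutions.*

(ii) *If $u$ varies in a bounded subset of $H^s$, then $\Phi_tu$ is bounded in $H^s$, uniformly for $t\in\mathbb R$.*

(iii) *If $u_\nu\rightharpoonup u$ and $t_\nu\to t$, then $\Phi_{t_\nu}u_\nu\rightharpoonup\Phi_tu$.*

PROOF. Multiplying (5.1) by $f$ shows that the $G_+$ factor of $fE$ is the trivialization of the solution with initial value $f*u$. So (i) follows from Theorem 4.3.

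Statement (ii) follows from Theorem 4.3, Theorem 2.7(ii) and Proposition 4.1.

For (iii), choose a bounded sequence $g_\nu$ with $g_\nu*0=u_\nu$. Every subsequence has a further subsequence with $g_\nu\to g$, and then $g*0=u$. Along it $m_\nu(0,t_\nu)\to m(0,t)$, by Theorem 2.7(iii). Now apply Proposition 4.1. ∎

**5.3 Proposition.** *For each bounded subset of $H^s$ there is $\rho$ such that $\mathcal E_{\Phi_tu}(\kappa)=\mathcal E_u(\kappa)$ for all $u$ in the set, all $t$, and all $\kappa\ge\rho$. In particular, $\Phi_t$ preserves the $L^2$ norm.*

PROOF. By Theorem 5.2(ii), we can choose $\rho$ so that Lemma 3.3 applies to all the potentials below.

First let $u\in C_c^\infty$, and use the notation of Proposition 4.2. Put
$$m(x,t)=E(x,t)^{-1}E_-Ue^{a\lambda x+b\lambda^jt}\in p^{-1}S_0.$$
By triangularity,
$$\omega_r^-(E_-U)=\omega_r^-(E_-),\qquad\Delta_r\,\omega_r^+(E_-U)=\omega_r^+(E_+).$$
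Hence $\omega_r^-(m(x,t))$ and $\Delta_r\omega_r^+(m(x,t))$ are entire and have norm $1$ on $\mathbb R$. They are bounded on $\mathbb C_+$, because $p\to1$ at infinity. So their norms are at most $1$ on $\mathbb C_+$.

The product of these norms is at least $|\Delta_r|$, since $\det m=1$. Thus, as $x$ varies, each $\log|\omega_r^\pm(m)|$ stays in an interval of length $-\log|\Delta_r|$. Lemma 3.3(iv) and (4.1) now give $\mathcal E_{\Phi_tu}\le\mathcal E_u$.

For general $u$, take $u_\nu\in C_c^\infty$ converging to $u$ in $H^s$. By Lemma 3.3(ii), Theorem 5.2(iii) and Fatou's lemma,
$$\mathcal E_{\Phi_tu}\le\liminf\mathcal E_{\Phi_tu_\nu}\le\lim\mathcal E_{u_\nu}=\mathcal E_u.$$
Reversing time gives equality. The last assertion follows from Lemma 3.3(iv). ∎

**5.4 Proposition.** *If $u\in C_c^\infty$, then $(x,t)\mapsto(\Phi_tu)(x)$ is a smooth solution of the $j$-th flow.*

PROOF. Take $g$ from Proposition 4.2 and its approximants $g_R$ from Lemma 2.4. Let $m_R$ be the corresponding factor in (5.1), and let $u_R$ be the corresponding smooth solution. By (2.3), each derivative of $u_R$ is a universal polynomial in the Laurent coefficients $m_{R,l}$ of $m_R$.

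Since $\det m_R=\det g_R$, the maps $m_R^{\pm1}$ are bounded for $|\lambda|\ge R_0$, uniformly in $R,x,t$. Extend $m_R$ to the lower half plane by $m_R(\bar\lambda)=(m_R(\lambda)^*)^{-1}$. Its jump at a real point $|\xi|>R_0$ is at most
$$C|m_R^*m_R-I|=C|g_R^*g_R-I|\le C|g^*g-I|.$$
Contracting a large circle onto $|\lambda|=R_0$ and the real slits gives
$$|m_{R,l}|\le CR_0^l+C\int_{|\xi|>R_0}|\xi|^{l-1}|g^*g-I|\,d\xi.$$
The right side is finite and independent of $R$. So a subsequence of $u_R$ converges in $C^\infty_{\rm loc}$ to a solution. By Theorem 5.2(iii), this solution is $\Phi_tu$. ∎

Let $H^\infty=\bigcap_\tau H^\tau$.

**5.5 Proposition.** *If $u\in C(\mathbb R,H^\infty)$ solves the $j$-th flow, then $u(t)=\Phi_tu(0)$, and the two notions of trivialization agree.*

PROOF. Let $E$ be the classical trivialization. Choose $g\in S_0$ with $g*0=u(0)$, and put $m(x,t)=E(x,t)^{-1}ge^{a\lambda x+b\lambda^jt}$. It suffices to prove that $m(x,t)\in\mathcal G_0$.

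The function $m$ satisfies (2.3), and $m(x,0)$ is bounded in $S_0$. By the equation in $t$, $m(x,t)$ is bounded in $x$ for fixed $t$ and $\lambda$.

Fix $t$, and choose $f\in S_0$ with $f*0=u(t)$. Factor $fe^{a\lambda x}=E_{u(t)}(x)\mu(x)$. Then
$$\mu(x)^{-1}m(x,t)=e^{-a\lambda x}he^{a\lambda x},\qquad h=f^{-1}m(0,t).$$
The left side is bounded in $x$. So $h$ is block diagonal, and $m(x,t)=\mu(x)h$.

Choose $x_\nu\to-\infty$ so that $m(x_\nu,0)\to m_-$ and $\mu(x_\nu)\to\mu_-$ in $S_0$. We have $m(x_\nu,0)*0=u(\cdot+x_\nu,0)\rightharpoonup0$. Hence $m_-$ fixes $0$ and is block diagonal.

Since $B(x_\nu,\cdot)\to b\lambda^j$ boundedly on compact time intervals, the equation in $t$ gives $m(x_\nu,t)\to m_-$ for each $\lambda$. Thus $h=\mu_-^{-1}m_-\in\mathcal G_0$, and $m(x,t)\in\mathcal G_0$. ∎

In particular, for $G_-^m$ and solutions that are continuous in $t$ with values in the Schwartz class, Theorem 5.2 gives the action of [TU2].

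## 6. Well-posedness of the $u(n)$-hierarchy

**6.1 Proposition.** *For $-\frac12<s\le0$, the map $\Phi:\mathbb R\times H^s\to H^s$ is continuous.*

PROOF. Let $u_\nu\to u$ and $t_\nu\to t$. Put $v_\nu=\Phi_{t_\nu}u_\nu$ and $v=\Phi_tu$, so that $v_\nu\rightharpoonup v$. If $s=0$, conservation of the norm completes the proof.

Suppose $s<0$, and fix a large $\kappa$. Let $y_\nu$ and $y$ be the solutions of (3.3) for $v_\nu$ and $v$. Then $y_\nu\to y$ locally uniformly. Also $\mathcal E_{v_\nu}(\kappa)\to\mathcal E_v(\kappa)$, by Proposition 5.3. Scheffé's lemma gives $F(I+y_\nu)\to F(I+y)$ in $L^1$, so $y_\nu\to y$ in $L^2$.

The $y_\nu$ are bounded in $H^{1+s}$, so they converge in $H^{1+\sigma}$. By Lemma 3.3(ii), $v_\nu\to v$ in $H^\sigma$.

Finally, Lemma 3.3(iii) and Proposition 5.3 give $\|v_\nu\|_{s,\rho}\asymp\|u_\nu\|_{s,\rho}$ for large $\rho$. The right side tends to $0$ as $\rho\to\infty$, uniformly in $\nu$. So the high frequencies of $v_\nu$ are uniformly small in $H^s$, and $v_\nu\to v$ in $H^s$. ∎

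For positive regularity we take finite differences of $\mathcal E_u$, a device used in [KVZ].

**6.2 Proposition.** *Let $N\ge1$, and let $w>0$ be nondecreasing on $[1,\infty)$, with $w(\kappa)\kappa^{1-2N}$ nonincreasing. If $\|u\|_2\le M$, then for all $t$,*
$$\int w(\max(1,|\xi|))\,|\widehat{\Phi_tu}|^2\le C\int w(\max(1,|\xi|))\,|\hat u|^2,$$
*where $C$ depends only on $a$, $M$ and $N$.*

PROOF. By monotone convergence we may assume that $w$ is bounded. For $\rho\ge1$, put $\|u\|_w^2=\int w(\max(\rho,|\xi|))|\hat u|^2$. We show that this is comparable to a conserved quantity when $\rho$ is large.

*Expansion.* In (3.3), $y\to0$ at $\pm\infty$ and $\det m$ is constant. Let $h_r$ be the blocks of $h$. Lemma 3.3(iv) gives
$$\mathcal E_u(\kappa)=-2\sum_r\alpha_r\log|\det h_r|\,\Big|_{-\infty}^\infty=2\operatorname{Re}\int\operatorname{tr}(Auy)\,dx. \tag{6.1}$$
Equation (3.3) can be solved in the same way for large negative $\kappa$. If $m$ is a bounded invertible solution for $\kappa$, then $(m^*)^{-1}$ is one for $-\kappa$. Hence (6.1) is odd in $\kappa$.

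Iterate (3.3), using $\|\mathcal Rf\|_2\le C|\kappa|^{-1}\|f\|_2$ and $\|\mathcal Rf\|_\infty\le C|\kappa|^{-1/2}\|f\|_2$. For large $|\kappa|$ this gives $\mathcal E_u=\sum_{l\ge2}e_l$, where $e_l(\kappa;u)=\operatorname{Re}L_l(\kappa;u,\dots,u)$. Here $L_l$ is a translation invariant $l$-linear form with
$$|L_l(\kappa;u_1,\dots,u_l)|\le C^l|\kappa|^{-l/2}\prod\|u_i\|_2. \tag{6.2}$$
Each $e_l$ is odd in $\kappa$, by homogeneity in $u$.

If all the $u_i$ have frequencies in $|\xi|\le K$, then every resolvent acts on frequencies of size at most $lK$. In that case $L_l$ is holomorphic for complex $|\kappa|\ge C_lK$, and it satisfies (6.2) there with a constant depending on $l$.

*The quadratic term.* With $c_{rq}=\alpha_r-\alpha_q$, we compute
$$e_2=\sum_{r\ne q}\int\frac{\kappa c_{rq}^2\,|\hat u_{rq}|^2}{\xi^2+\kappa^2c_{rq}^2}\,d\xi.$$
Define constants $\beta_r$ by the partial fraction expansion
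$$\frac{z^N}{\prod_{r=1}^{N+1}(z+r^2)}=\sum_{r=1}^{N+1}\frac{r\beta_r}{z+r^2},$$
and put $Df(\kappa)=\sum\beta_rf(r\kappa)$. Expanding at $z=0$ shows that $D$ annihilates $\kappa^{-1},\kappa^{-3},\dots,\kappa^{1-2N}$. Also
$$De_2\asymp\int\frac{\kappa\,\xi^{2N}}{(\xi^2+\kappa^2)^{N+1}}|\hat u|^2d\xi.$$
The hypotheses on $w$ therefore give
$$w(\rho)\|u\|_2^2+\int_\rho^\infty w\,De_2\,d\kappa\asymp\|u\|_w^2. \tag{6.3}$$

*The higher terms.* By (6.2), the sum of the terms with $l\ge4N+2$ is $O(\kappa^{-2N-1}\|u\|_2^2)$.

Fix $3\le l<4N+2$. Let $u_{\le K}$ be the sharp frequency cutoff, and write
$$e_l(u)=e_l(u_{\le\rho})+\sum_{K=2\rho,4\rho,\dots}f_K,\qquad f_K=e_l(u_{\le K})-e_l(u_{\le K/2}).$$
Let $u^K$ be the part of $u$ with $K/(2l)<|\xi|\le K$. Every term of $f_K$ has one input of frequency greater than $K/2$. Since the frequencies must sum to zero, it has another of frequency greater than $K/(2l)$. So (6.2) gives $|f_K|\le C\kappa^{-3/2}\|u^K\|_2^2$.

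For $\kappa\ge2C_lK$, the Laurent series of $f_K$ contains only odd negative powers. Cauchy's estimates then give
$$|Df_K|\le C(K/\kappa)^{2N+1}K^{-3/2}\|u^K\|_2^2.$$
Together these bounds yield
$$\int_\rho^\infty w|Df_K|\,d\kappa\le C\rho^{-1/2}w(K)\|u^K\|_2^2.$$
The term $e_l(u_{\le\rho})$ obeys the same bound, with $K=\rho$ and $u$ in place of $u^K$. Summing over $K$ and $l$,
$$\int_\rho^\infty w\,|D\mathcal E_u-De_2|\,d\kappa\le C\rho^{-1/2}\|u\|_w^2.$$

Choose $\rho$ large in terms of $M$ and $N$. Then (6.3) remains true with $\mathcal E_u$ in place of $e_2$. Its left side is now conserved, by Proposition 5.3. ∎

**6.3 Theorem.** *For every $s>-\frac12$, the maps $\Phi_t$ form a continuous flow $\mathbb R\times H^s\to H^s$. The orbit of a bounded set is bounded. For $u\in H^\infty$, the curve $\Phi_tu$ is the unique solution of the $j$-th flow in $C(\mathbb R,H^\infty)$ with initial value $u$.*

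PROOF. For $s\le0$, continuity and boundedness are Proposition 6.1 and Theorem 5.2(ii).

Let $s>0$, and take $N>s+1$. Boundedness follows from Proposition 6.2 with $w=\kappa^{2s}$. Suppose $u_\nu\to u$ in $H^s$ and $t_\nu\to t$. Choose $\phi$ increasing to $\infty$, with $\phi(\kappa)/\kappa$ nonincreasing, so slowly that the $u_\nu$ are bounded for the weight $w=\kappa^{2s}\phi$. By Proposition 6.2, the high frequencies of $\Phi_{t_\nu}u_\nu$ are uniformly small in $H^s$. Convergence in $L^2$ therefore implies convergence in $H^s$.

For $u\in H^\infty$, approximate by compactly supported potentials and pass to the limit in Proposition 5.4. This gives a solution, and it is unique by Proposition 5.5. ∎

## 7. Loops that preserve finite mass

Say that $g\in G_-$ *preserves finite mass* if for each potential $u\in L^2$ there is $\tilde u\in L^2$ with $gE_u(x)\in E_{\tilde u}(x)G_-$ for all $x$. A function on $\mathbb C_+$ is of *bounded type* if it is a quotient of bounded holomorphic functions.

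**7.1 Theorem.** *For $g\in G_-$ the following are equivalent:*

(i) *$g$ preserves finite mass.*

(ii) *The ratios of the entries of $g$ continue to functions of bounded type on $\mathbb C_+$.*

(iii) *Near $\infty$ in $\mathbb C_+$ we have $g=\phi f$, where $f\in S_0$ and $\phi$ is a scalar function holomorphic at $\infty$ with $\phi(\infty)=1$.*

PROOF. (i)⇒(ii). Given $f\in S_0$, put $u=f*0$, and choose $f_1\in S_0$ with $f_1*0=\tilde u$. Let $h=f_1^{-1}gf$. Comparing the three factorizations shows that, for each $x$, the map $e^{-a\lambda x}he^{a\lambda x}$ is bounded on some half plane $\operatorname{Im}\lambda>c(x)$.

Each entry of $h^o$ is thus bounded on a half plane and decays faster than any exponential along the imaginary axis. Hence $h^o=0$.

Taking $f=I$ gives $g=g_0h$, with $g_0\in S_0$ and $h$ block diagonal. Next take $f=I+e_{pq}/(\lambda+i)$, where $e_{pq}$ is a matrix unit and $p,q$ lie in different blocks. We obtain $hfh^{-1}=f_2h_2$, with $f_2\in\mathcal G_0$ and $h_2$ block diagonal. The block diagonal part of the left side is $I$, so $h_2=(f_2^d)^{-1}$.

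It follows that $he_{pq}h^{-1}$ is of bounded type, and so is $ge_{pq}g^{-1}$. These $e_{pq}$ generate the full matrix algebra. So all the products $g_{ip}(g^{-1})_{ql}$ are of bounded type, which gives (ii).

(ii)⇒(iii). Write $g/g_{11}=G/q$, with $G$ and $q$ bounded and holomorphic on $\mathbb C_+$. Choose $R$ so that $g/g_{11}$ is holomorphic for $R\le|\lambda|\le\infty$. In the canonical factorization of $q$, let $q_1$ be the product of the Blaschke, singular and outer factors carried by $|\lambda|\le2R$.

Then $q_1$ is bounded and is holomorphic at $\infty$, where we normalize it to equal $1$. Also $q_1/q$ is bounded on $\mathbb C_+\cap\{|\lambda|\le R\}$. So $f=q_1g/g_{11}$ is bounded on $\mathbb C_+$ and holomorphic at $\infty$, with $f(\infty)=I$. Thus $f\in S_0$.

(iii)⇒(i). Factor $fE_u=E_{f*u}\tilde f$. Then $E_{f*u}^{-1}gE_u=\phi\tilde f$ is holomorphic in a punctured neighborhood of $\infty$. It and its inverse are bounded in the upper half of that neighborhood. By the reality condition it is bounded in the lower half too. So it belongs to $G_-$. ∎
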